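\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\mathtt n}
\newcommand{\h}{\mathsf h}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}

\begin{document}

\begin{center}
{\Large\bf ON THE FORMATION AND STABILITY OF THE BOW SHOCK\\[3mm] IN HYPERSONIC POTENTIAL FLOW}
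\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The unsteady potential flow which arises when a strictly convex body is suddenly placed in a uniform stream of large Mach number is studied, in any dimension and without symmetry. On the windward side, the flow is shown to exist for all times, to contain a single shock, and to converge exponentially to a steady transonic flow with a detached shock. This limit is proved to be nonlinearly asymptotically stable. The proofs rest on an energy inequality of Friedrichs type which is uniform in time and in the thickness of the shock layer.
\end{abstract}

\tableofcontents

\section{Introduction}

A blunt body in a supersonic stream is preceded by a detached shock, the \emph{bow shock}. Behind it the gas is subsonic near the nose and becomes supersonic further along the body \cite{CF,HP}. Gas dynamics takes for granted that the evolution selects this pattern. Indeed, since the work of Moretti and Abbett \cite{MA}, the standard way to compute it has been to integrate the unsteady equations until the solution settles. The stability of bow shocks is still being investigated numerically, see e.g.\ \cite{AL}.

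The rigorous results on bow shocks known to us concern steady planar flows. Bae and Xiang \cite{BX} constructed detached shocks ahead of symmetric blunted wedges which are of strong type at infinity. Elling \cite{E} recently obtained bow shocks of weak type. In both cases the flow behind the shock is subsonic. For hypersonic flow past curved wedges see Hu and Qu \cite{HQ} and the approximate transonic solutions of Hu \cite{H}. As for the evolution, shock fronts in potential flow exist for a short time by Majda and Thomann \cite{MT}. The impulsive start of a \emph{sharp} wedge was solved by Elling and Liu \cite{EL} and by Bae, Chen and Feldman \cite{BCF}; there the solution is self-similar and the shock is attached. A blunt body has a length scale, so no such reduction is available, and we know of no result on its flow for large times.

This paper proves that the bow shock forms and is stable in hypersonic potential flow. Let $n\ge2$ and $\gamma>1$. The density $\rho$, the potential $\varphi$ and the speed of sound $c$ satisfy
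\begin{equation}\label{eq:flow}
\p_t\rho+\dv(\rho\nabla\varphi)=0,\qquad \rho=(1-2\p_t\varphi-|\nabla\varphi|^2)^{\frac1{\gamma-1}},\qquad c^2=\tfrac{\gamma-1}2\rho^{\gamma-1}
\end{equation}
in $\RR^n$. Across a shock, $\varphi$ is continuous and the first equation holds in the sense of distributions. On the body we impose the slip condition $\p_\nu\varphi=0$, where $\nu$ is the outer unit normal. In suitable units a uniform stream has potential $\varphi_\infty=qx_1$ and density $\e$, with $q^2=1-\e^{\gamma-1}$. Its Mach number tends to infinity as $\e\to0$.

\begin{definition}\label{def:nose}
A \emph{blunt nose} is a compact connected smooth domain $\Gamma$ in the boundary of a smooth convex body such that the principal curvatures are positive on $\Gamma$, $e_1\cdot\nu<0$ on $\Gamma$, and the outer unit conormal $\n$ satisfies $e_1\cdot\n>\sqrt{(\gamma-1)/2}\,|e_1\cdot\nu|$ on $\p\Gamma$.
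\end{definition}

The last condition will make $\p\Gamma$ a supersonic exit, where nothing has to be prescribed. For a compact body of positive curvature, every compact part of the windward side lies in a blunt nose (Section~\ref{sec:ex}). We solve \eqref{eq:flow} in the region $\{p+z\nu(p)\mid p\in\Gamma,\ z>0\}$. On $\Gamma$, with induced metric $g$, put
\[
u=q\nabla^gx_1,\qquad Q=-q\,e_1\cdot\nu,\qquad \rho_0=(1-|u|^2)^{\frac1{\gamma-1}},
\]
so that $\varphi_\infty=qx_1(p)-Qz$. We describe a flow with one shock by a \emph{layer function} $\W(t,p,y)>0$, $0\le y\le1$, with $\p_y(y\W)>0$, through
\begin{equation}\label{eq:layer}
z=\e y\W,\qquad \varphi=qx_1(p)-\e Q\W .
\end{equation}
The body is $y=0$, the shock is $y=1$, and beyond the shock $\varphi=\varphi_\infty$. The potential is then automatically continuous. To leading order the layer function will be the solution $h(t,p)$ of
\begin{equation}\label{eq:h}
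\p_t(\rho_0h)+\dv_g(\rho_0hu)=Q,\qquad h|_{t=0}=0 .
\end{equation}
Fix a smooth nondecreasing function $r(t)$ with $r=t$ near $0$ and $r=1$ for $t\ge2$. Our first result solves the starting problem, whose data are the undisturbed stream.

\begin{theorem}[Formation]\label{thm:1}
Let $\Gamma$ be a blunt nose and $\ell$ a sufficiently large integer. There are $\e_0,C,\delta_0>0$ such that for $0<\e\le\e_0$ the equations \eqref{eq:flow} with the slip condition have exactly one solution of the form \eqref{eq:layer}, defined for all $t>0$, with
\begin{equation}\label{eq:bound}
\|(\W-h)/r\|_{C^\ell([0,\infty)\times\Gamma\times[0,1])}\le C\e .
\end{equation}
It has the initial values $(\rho,\nabla\varphi)=(\e,qe_1)$, and the density increases across its shock. There is a steady solution $\W_*$ such that
\[
\|\W(t)-\W_*\|_{C^\ell}\le Ce^{-\delta_0t}\qquad\text{for all }t\ge0 .
\]
The shock of $\W_*$ is detached, and the flow behind it is subsonic near the tip of the body and supersonic over $\p\Gamma$.
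\end{theorem}

The second result concerns general perturbations of the limit. As usual, Cauchy data are \emph{compatible to order $j$} if they are the data of a function which satisfies the slip condition and solves the remaining equations up to an error $O(t^j)$.

\begin{theorem}[Asymptotic stability]\label{thm:2}
For every $\ell$ there are integers $N>K$ and $\e_0>0$ with the following property. Let $\e\le\e_0$, and let $\W^\flat\in C^N([0,1]\times\Gamma\times[0,1])$ define Cauchy data compatible to order $N-2$, with $d:=\|\W^\flat-\W_*\|_{C^N}\le\e^N$. Then there is a solution $\W$ with these data for all $t\ge0$, and
\[
\|\W(t)-\W_*\|_{C^\ell}\le\e^{-K}d\,e^{-\delta t}.
\]
The rate $\delta>0$ depends neither on $\e$ nor on $\ell$.
\end{theorem}

The theorems say nothing about the wake or about moderate Mach numbers. Potential flow also ignores the entropy and vorticity produced by the shock, so we make no claim for the full Euler equations.

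The method comes from the theory of Friedrichs systems \cite{F}, in the geometric form of Ginoux and Murro \cite{GM}. They solve symmetric systems on globally hyperbolic manifolds with timelike boundary by combining two signs. An admissible boundary condition controls the flux through the boundary, and a weight $e^{-\lambda t}$ makes the system positive. With its acoustic metric the shock layer is such a manifold, and the linearized shock condition is admissible. A decreasing weight, however, permits exponential growth. Our main point is that positivity holds with an \emph{increasing} weight. Waves crossing the layer are absorbed by the shock. Waves running along the layer lose frequency, because the flow over a convex body expands in all directions.

We borrow several further tools. The expansion in $\e$ is the thin shock layer approximation \cite{HP}, and \eqref{eq:layer} is a variant of the partial hodograph transformation \cite{MT}. We linearize with Alinhac's good unknown \cite{A}. The commutation with a timelike field follows the red-shift method of Dafermos and Rodnianski \cite{DR}, and the iteration is that of Moser \cite{M}.

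Section~\ref{sec:prelim} fixes the domain, linearizes the problem and constructs approximate solutions. The energy inequality is proved in Section~\ref{sec:energy} and used in Section~\ref{sec:linear} to solve the linearized problem. Section~\ref{sec:global} contains the proofs of the two theorems, and Section~\ref{sec:ex} gives examples.

\subsection*{Notation and convention}
\begin{itemize}
\item[-] $U=\p_t+u$ and $c_0^2=\frac{\gamma-1}2\rho_0^{\gamma-1}$. Greek indices refer to the \emph{horizontal} variables $(t,p)$.
\item[-] $|f|_i$ is the $C^i$ norm in $(t,p,y)$, and $|f|_{i,\theta}=\max_{j\le i}\theta^{-j}|f|_j$. We always have $\theta\ge1/\e$.
\item[-] $\chi$ is a smooth function with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.
\item[-] We treat $q$ as a parameter in a small interval $[q_0,1]$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $q,\e,\theta$ and time. They may depend on the order of differentiation and on the bound $R$ below, and $\e$ is small in terms of these.
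\end{itemize}

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{The thin layer}

We have $\nabla^gu=Q\,\mathrm{II}$, where $\mathrm{II}>0$ is the second fundamental form. By Definition~\ref{def:nose}, for $q_0$ close to $1$ there is $\kappa>0$ such that
\begin{equation}\label{eq:convex}
\nabla^gu\ge\kappa g,\qquad \dv_gu\ge\kappa,\qquad u(c_0^2)\le0\quad\text{on }\Gamma,\qquad u\cdot\n>c_0\quad\text{on }\p\Gamma .
\end{equation}
We set $\delta=\kappa/8$.

\begin{lemma}\label{lem:transport}
For $f\in C^i$ the equation $\dv(rH\rho_0U)=f$ on $[0,\infty)\times\Gamma$ has a unique bounded solution $H$, and $|H|_i\lesssim|f|_i$. In particular $h/r$ is smooth with bounded derivatives. It has a positive lower bound, and $|h(t)-h_*|\lesssim e^{-\kappa t}$ for a smooth function $h_*>0$ on $\Gamma$.
\end{lemma}
\begin{proof}
The backward flow $\Phi_{-\tau}$ of $u$ maps $\Gamma$ into itself, and $|d\Phi_{-\tau}|\le e^{-\kappa\tau}$ by \eqref{eq:convex}. By the variational equations its higher derivatives also decay exponentially. Integration along $U$ gives
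\[
(rH\rho_0)(t,p)=\int_0^t\exp\Big(-\int_0^\tau\dv_gu(\Phi_{-\tau'}p)\,d\tau'\Big)f(t-\tau,\Phi_{-\tau}p)\,d\tau .
\]
The kernel and its derivatives are $O(e^{-\kappa\tau})$. All claims follow, using the substitution $\tau=t\tau''$ near $t=0$.
\end{proof}

We shall work in two settings at once. For Theorem~\ref{thm:1}, $r$ is the function fixed above and $\h:=h/r$. For Theorem~\ref{thm:2}, $r:=1$ and $\h:=h_*$. In both we write $\W=rW$.

\subsection{Reduction to a fixed domain}

Let $J=\rho(\p_t+\nabla\varphi)$ be the mass current and $J_\infty$ that of the stream. Then \eqref{eq:flow} says that $J-J_\infty$ is divergence free in the layer and tangent to the shock. Put $Z=\e yrW$, and let $\jmath$ be the Jacobian of the normal coordinates $(p,z)$. Pulling back $J-J_\infty$ as a density relative to $dt\,d\mathrm{vol}_g\,dy$ gives
\[
\F^\alpha=\jmath\,Z_y\,(J-J_\infty)^\alpha,\qquad \F^y=\jmath\,\big[(J-J_\infty)^z-(J-J_\infty)^\alpha\p_\alpha Z\big],
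\]
where $J$ is computed from
\begin{equation}\label{eq:grad}
\p_z\varphi=-\frac{QW_y}{W+yW_y},\qquad \p_\alpha\varphi=q\p_\alpha x_1-\e\p_\alpha(QrW)-\p_z\varphi\,\p_\alpha Z .
\end{equation}
The slip condition becomes $W_y|_{y=0}=0$. \emph{From now on all unknowns and their variations satisfy it.} The remaining equations are
\[
\N(W):=\big(\dv\F,\ \F^y|_{y=1}\big)=0 .
\]
Near $\h$, $\N(W)$ is a smooth function of the $2$-jet of $W$, uniformly in $t\ge0$ and $\e$. It is autonomous for $t\ge2$. Let $\K_m(R,\theta)$ be the set of $W=\h+\e W_1$ with $|W_1|_i\le R\,\theta^{(i-4)_+}$ for $i\le m$.

\subsection{The linearized problem}

Define $s$ by $ds=dt/r$, and let $\Dv$ be the divergence relative to $ds\,d\mathrm{vol}_g\,dy$. Choose finitely many vector fields $Z_j$ spanning $T\Gamma$, and put
\[
X=rU=\p_s+ru,\qquad D_y=\e^{-1}\p_y .
\]
The symbol $\p$ denotes any of the fields $X,rZ_j$, and $D$ denotes any of these or $D_y$. The fields $\p$ commute with $\p_y$ and have bounded divergence. Their brackets are combinations of them with smooth bounded coefficients. Norms of tensors refer to their coefficients in the fields $D$.

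\begin{lemma}\label{lem:lin}
Let $W\in\K_m(R,\theta)$, and for a variation $\dot W$ put $v=r(Q+y\p_z\varphi)\dot W$. Then $\p_yv|_{y=0}=0$ and $\N'(W)\dot W=\T(W)\dot W+\mathcal R$, where
\[
\T(W)\dot W=\frac\e r\,(\e Lv,-Bv),\qquad Lv=-\Dv(a\,dv),\qquad Bv=\big[\e\,a(dy,dv)+\Dv(bv)\big]_{y=1}.
\]
Here $|\mathcal R|_0\lesssim|\N(W)|_1|\dot W|_1$, and $\mathcal R=0$ if $\N(W)=0$. The symmetric tensor $a$ and the horizontal field $b$ have the form $a=a_0+\e a_1$ and $b=b_0+\e b_1$, with
\begin{gather}
a_0=\varpi\,\big(G+G_y\,D_y\otimes D_y-X\otimes X\big),\qquad b_0=\frac{\rho_0}Q\,X,\label{eq:a0}\\
\varpi=\h\rho_0/c_0^2,\qquad G=r^2c_0^2g^{-1},\qquad G_y=c_0^2/\h^2,\notag\\
|a_1|_i+|b_1|_i\lesssim\theta^{(i-3)_+}\qquad(i<m).\label{eq:a1}
\end{gather}
At $y=0$ the vector $a\,dy$ is a multiple of $\p_y$.
\end{lemma}
\begin{proof}
At a fixed point of spacetime, the variation of $\varphi$ is $-\e Qr\dot W-\p_z\varphi\,\dot Z=-\e v$. The variation of $J$ is therefore $-\e A\,dv$, where
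\[
A=\rho\big(\text{Euclidean cometric}-c^{-2}(\p_t+\nabla\varphi)\otimes(\p_t+\nabla\varphi)\big).
\]
The coordinates move by $\xi\p_y$ with $\xi=y\dot W/(W+yW_y)=yv/(rQW)$. Hence $\dot\F=-\e\mathcal A\,dv+\Lie_{\xi\p_y}\F$, where $\mathcal A$ is the pulled-back density of $A$. For the vector density $\F$ we have
\[
\dv(\Lie_{\xi\p_y}\F)=\p_y(\xi\dv\F),\qquad (\Lie_{\xi\p_y}\F)^y=\xi\dv\F-\p_\alpha(\xi\F^\alpha).
\]
The terms containing $\dv\F$ form $\mathcal R$. The others give $\T$, with $a=r\mathcal A/\e$ and $b=\F^\alpha\p_\alpha/(\e QW)$. Explicitly, with $\omega=dz-\p_\alpha Z\,dx^\alpha$,
\[
\mathcal A^{\alpha\beta}=\jmath Z_yA^{\alpha\beta},\qquad \mathcal A^{\alpha y}=\jmath A(dx^\alpha,\omega),\qquad \mathcal A^{yy}=\jmath A(\omega,\omega)/Z_y .
\]
By \eqref{eq:grad}, the coefficients of $a$ and $b$ are smooth functions of $\e$ and of the $1$-jet of $W_1$, and at $\e=0$ they reduce to \eqref{eq:a0}. The chain rule and interpolation give \eqref{eq:a1}. At $y=0$ we have $\p_z\varphi=0$ and $\p_\alpha Z=0$, so $\mathcal A^{\alpha y}=0$ and $\p_yv=0$.
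\end{proof}

\subsection{Approximate solutions}

Consider the setting of Theorem~\ref{thm:1}. Write $W=H(t,p)+\e\int_1^yP\,dy'$ with $P|_{y=0}=0$, and put $\Xi=(H,P)$. Define $\G=(\G_1,\G_2)$ by
\[
\G_1=\e^{-1}\int_0^1\p_\alpha\F^\alpha\,dy-Q,\qquad \G_2=\e^{-1}\Big(\F^y+\int_0^y\p_\alpha\F^\alpha\,dy'\Big)-Q .
\]
Then $\G_2|_{y=0}=0$ and $\N(W)=\e(\p_y\G_2,\ \G_2|_{y=1}-\G_1)$. Thus $\N=0$ is equivalent to $\G=0$. By \eqref{eq:grad}, $\G$ maps $C^{i+2}$ to $C^i$ and is smooth in $\Xi$ and $\e$. At $\e=0$ it equals
\begin{equation}\label{eq:G0}
\G^0(\Xi)=\Big(\dv(rH\rho_0U)-Q,\ -\frac{\rho_0QP}H+yrH\dv(\rho_0U)\Big).
\end{equation}

Near $t=0$, the map $\G$ involves derivatives of $\Xi$ only through $t\p_t$ and $t\p_p$. Let $\Xi_j$ be the Taylor coefficients of $\Xi$ in $t$. Then $\G|_{t=0}$ depends only on $\Xi_0$. For $j\ge1$, the $j$-th coefficient of $\G$ is an affine function of $\Xi_j$ whose remaining data are $\Xi_0,\dots,\Xi_{j-1}$. The dependence on $\Xi_j$ involves no derivatives. At $\e=0$ and $\Xi_0=(Q/\rho_0,0)$, the differential with respect to $\Xi_j$ is, for every $j\ge0$,
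\begin{equation}\label{eq:indicial}
(\dot H,\dot P)\longmapsto\big((j+1)\rho_0\dot H,\ -\rho_0^2\dot P\big).
\end{equation}
This map is invertible on every $C^i$.

\begin{lemma}\label{lem:approx}
For all $m,K,K'$ and small $\e$ there is $W^a$ with $|W^a-\h|_m\lesssim\e$ and $|\N(W^a)|\le\e^K\min(1,t)^{K'}$.
\end{lemma}
\begin{proof}
The system \eqref{eq:G0} is triangular. By Lemma~\ref{lem:transport} it has a solution with $H=\h$, and its linearization there is invertible on smooth functions with bounded derivatives. So $\G=0$ has a formal power series solution in $\e$. A truncation of it gives $\G=O(\e^{K+1})$ in any prescribed $C^i$.

Now add terms $(1-\chi(t))t^j\dot\Xi_j$, for $j=0,\dots,K'$ in turn, so as to cancel the Taylor coefficients of $\G$ at $t=0$. By \eqref{eq:indicial} this is possible with $\dot\Xi_j=O(\e^{K+1})$. For $j=0$ one uses the inverse function theorem, and for $j\ge1$ a Neumann series. Only finitely many derivatives are lost, and Taylor's formula gives the bound.
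\end{proof}

\section{Energy inequality}\label{sec:energy}

In this section $a$ and $b$ are as in Lemma~\ref{lem:lin}. We work in a time strip $(0,T]\times\Gamma\times[0,1]$. Its boundary consists of the body $y=0$, the shock $S=\{y=1\}$ and the exit $\Sigma=\{t=T\}\cup\{p\in\p\Gamma\}$. Let $\zeta(t)=1-\chi(t-1)$, and define a weight $w=e^{-\psi(s)}$ by
\[
\psi_s=2\lambda\zeta-\kappa/2 .
\]
The constant $\lambda$ will be large. Note that $w$ grows like $e^{4\delta t}$ for $t\ge3$.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm of $L^2(w\,ds\,d\mathrm{vol}_g\,dy)$. The norm $\|\cdot\|_S$ is the corresponding one on $S$, and $\|\cdot\|_\Sigma$ is defined by the flux of $wX$, which points outward on $\Sigma$. The fundamental theorem of calculus in $y$ and the divergence theorem for $wf^2X$ give, for $f$ vanishing near $t=0$,
\begin{equation}\label{eq:trace}
\|f\|_S^2\lesssim\|f\|^2+\e\|f\|\|D_yf\|,\qquad \|f\|^2\lesssim\|f\|_S^2+\e^2\|D_yf\|^2,\qquad \|f\|_\Sigma^2\lesssim\|f\|\big(\|f\|+\|Xf\|\big).
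\end{equation}
For functions $v$ and $F$, summing over all products of the indicated length, put
\[
E_k=\|D\p^kv\|,\qquad A_k=\sum_{i<k}\theta^{k-1-i}\big(\|\p^iv\|+\|D\p^iv\|\big),\qquad F_k=\sum_{i\le k}\theta^{k-i}\|\p^iF\| .
\]

\begin{theorem}[Energy inequality]\label{thm:energy}
Let $1\le k\le m-3$. There is $\lambda$, depending on $k$ but not on $R$, such that the following holds for small $\e$, uniformly in $T$. If $v\in C^{k+2}$ vanishes near $t=0$ and satisfies $Lv=F$, $Bv=0$ and $\p_yv|_{y=0}=0$, then
\[
A_{k+1}\lesssim\theta F_k .
\]
\end{theorem}

We prepare the proof with three lemmas. The first is Green's identity together with the admissibility of the boundary conditions. Put
\[
\B(V)=\e^{-1}\|XV\|_S^2+\|DV\|_S^2+\|DV\|_\Sigma^2 ,
\]
and note that by \eqref{eq:a0}
\begin{equation}\label{eq:coercive}
|DV|^2\lesssim a(dV,dV)+C|XV|^2 .
\end{equation}

\begin{lemma}\label{lem:green}
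Let $V\in C^2$ vanish near $t=0$ and satisfy $\p_yV|_{y=0}=0$. Assume that
\begin{equation}\label{eq:bc}
|D_yV+(\h/Q)XV|\lesssim\e|\p V|+e\quad\text{on }S
\end{equation}
for a function $e\ge|V|$. Let $\Lambda\ge1$ and $Y=X+\Lambda y\p_y$, and let $\mu(t,p)$ be bounded in $C^1$. Then, with constants $c,C>0$ depending on $\Lambda$ and $\mu$,
\[
c\,\B(V)+\int w\,\mathsf Q(dV,dV)\le(LV,YV+\mu V)+C\big(\e\|DV\|^2+\|DV\|\|V\|+\e^{-1}\|e\|_S^2+\|V\|_\Sigma^2\big),
\]
where
\[
\mathsf Q=\big(\mu-\tfrac12\Dv Y+\tfrac12\psi_s\big)a_0-\tfrac12\Lie_Xa_0+\Lambda\varpi G_y\,D_y\otimes D_y+\psi_s\varpi\,X\otimes X .
\]
\end{lemma}
\begin{proof}
Integrate by parts, using
\[
2a(dV,dYV)=Y\big(a(dV,dV)\big)-(\Lie_Ya)(dV,dV).
\]
We have $\Lie_{y\p_y}a=-2\varpi G_y\,D_y\otimes D_y+O(\e)$, $a_0(dV,ds)=-\varpi XV$ and $YV=XV+O(\e|DV|)$. So the interior terms are $\int w\,\mathsf Q(dV,dV)+O(\e\|DV\|^2+\|DV\|\|V\|)$. There is no contribution from $y=0$.

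On $S$ the integrand is $w$ times
\[
-a(dy,dV)\big(XV+\e\Lambda D_yV+\mu V\big)+\tfrac\Lambda2\,a(dV,dV).
\]
By \eqref{eq:bc}, $-\e\,a(dy,dV)=(\rho_0/Q)XV+O(\e|\p V|+e)$ and $|D_yV|\lesssim|XV|+\e|\p V|+e$. We use \eqref{eq:coercive} and the inequality $2|\p V||XV|\le\e^{1/2}(|\p V|^2+\e^{-1}|XV|^2)$. For small $\e$, they bound the integrand below by $c(\e^{-1}|XV|^2+|DV|^2)-C\e^{-1}e^2$.

On $\Sigma$, let $\omega$ be the outer conormal with $\omega(X)=1$. By \eqref{eq:convex}, $a_0(\omega,\omega)$ is negative, uniformly. Write $dV=(XV)\omega+\omega'$, so that $\omega'(X)=0$. Up to $O(\e|DV|^2+|DV||V|)$, the integrand is
\[
\tfrac12a_0(dV,dV)-a_0(\omega,dV)XV=\tfrac12a_0(\omega',\omega')-\tfrac12a_0(\omega,\omega)(XV)^2\ge c|DV|^2 .\qedhere
\]
\end{proof}

The second lemma treats the derivatives of highest order.

\begin{lemma}\label{lem:top}
Under the assumptions of Theorem~\ref{thm:energy}, $E_k^2\lesssim\e^{-1}A_k^2+F_k^2$.
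\end{lemma}
\begin{proof}
Call a quantity \emph{negligible} if, for every $\eta>0$ and all sufficiently small $\e$, it is at most $\eta E_k^2+C_\eta(\e^{-1}A_k^2+F_k^2)$. It suffices to show that $E_k^2$ is negligible.

\emph{Step 1: commutation.} Let $a^{yy}$ be the coefficient of $D_y\otimes D_y$ in $a$, and let $a_0^H$ be the horizontal part of $a_0$. After division by $a^{yy}$ the problem reads
\begin{gather}
-D_y^2v-(a_0^H/a_0^{yy})\cdot\p^2v+\e c_1D\p v+c_2Dv=F/a^{yy},\label{eq:normal}\\
D_yv+(\h/Q)Xv=\e c_3\p v+c_4v\quad\text{on }S.\notag
\end{gather}
Since $D_ya=\p_ya_1$, \eqref{eq:a1} gives $|c_1|_i+|c_3|_i\lesssim\theta^{(i-3)_+}$ and $|c_2|_i+|c_4|_i\lesssim\theta^{(i-2)_+}$. Let $V=\p^kv$ be any derivative of order $k$. By the Leibniz rule, $\|LV\|\lesssim E_k+A_k+F_k$. Moreover $V$ satisfies the assumptions of Lemma~\ref{lem:green} with
\[
e=|\p^kv|+\sum_{i<k}\theta^{k-1-i}|\p^iv| .
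\]
By \eqref{eq:trace}, $\e^{-1}\|e\|_S^2$ and $\|\p^kv\|_\Sigma^2$ are negligible. Lemma~\ref{lem:green} with $\Lambda=1$ and $\mu=0$ therefore gives
\begin{equation}\label{eq:crude}
\B(V)\lesssim E_k^2+\text{negligible terms}.
\end{equation}

\emph{Step 2: the derivative $V=X^kv$.} Put $V_-=X^{k-1}v$. Keeping the leading commutator in \eqref{eq:normal}, we obtain
\[
\|LV+k\,\mathsf C\cdot\p^2V_-\|\lesssim\e E_k+A_k+F_k,\qquad \mathsf C:=-a_0^{yy}\,\Lie_X(a_0/a_0^{yy}).
\]
The tensor $\mathsf C$ is horizontal. In $(\mathsf C\cdot\p^2V_-,XV)$, move one derivative $\p$ onto $XV$ and then move $X$ back. The result is
\[
\int w\,\mathsf C(dV,dV)+O\big(A_k(E_k+A_k)+\|\p V_-\|_\Sigma\|DV\|_\Sigma\big),
\]
and the error is negligible by \eqref{eq:crude}. The products of $LV$ with $y\p_yV=\e yD_yV$ and with $\mu V$ are negligible too. By Lemma~\ref{lem:green}, $\int w\,(\mathsf Q+k\mathsf C)(dV,dV)$ is thus bounded above by a negligible quantity.

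Since $\Lie_XX=0$, formula \eqref{eq:a0} gives
\[
\mathsf Q+k\mathsf C=\mu'a_0+\varpi\Big[-(k+\tfrac12)\Lie_XG+\big(\Lambda G_y-(k+\tfrac12)XG_y\big)D_y\otimes D_y+\psi_s\,X\otimes X\Big],
\]
where $\mu'-\mu$ is a smooth bounded function of $(t,p)$ independent of $\mu$. Choose $\mu$ so that $\mu'=\lambda\zeta-\kappa$. Convexity enters through \eqref{eq:convex}, which yields
\[
-\Lie_XG\ge2(r\kappa-r')\,G .
\]
Consequently $\varpi^{-1}(\mathsf Q+k\mathsf C)$ is at least
\[
\big((2k+1)(r\kappa-r')+\lambda\zeta-\kappa\big)G+\big((\Lambda+\mu')G_y-(k+\tfrac12)XG_y\big)D_y\otimes D_y+\big(\lambda\zeta+\tfrac\kappa2\big)X\otimes X .
\]
For $t\ge2$ we have $r=1$, and the first coefficient is at least $2\kappa$. For $t\le2$ we have $\zeta=1$, and it is positive once $\lambda$ is large. Then a large $\Lambda$ makes the second coefficient uniformly positive. Hence $\|DX^kv\|^2$ is negligible.

\emph{Step 3: the other derivatives.} For any $V=\p^kv$, integrate $(LV,V)$ by parts. By \eqref{eq:coercive} and \eqref{eq:bc},
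\[
\|DV\|^2\lesssim\|XV\|^2+\big(\|LV\|+\|DV\|\big)\|V\|+\B(V)^{1/2}\big(\e^{-1/2}\|e\|_S+\|V\|_\Sigma\big)+\e^{-1}\|e\|_S^2 .
\]
By Step 1, all terms on the right except the first are negligible. Suppose the product $\p^k$ contains a field $rZ_j$. Then $XV=rZ_jV'+O(\sum_{i\le k}|\p^iv|)$, where $V'$ is a derivative of order $k$ containing one more factor $X$ than $V$. Descending induction on the number of factors $X$, starting from Step 2, shows that every $\|DV\|^2$ is negligible.
\end{proof}

The factor $\e^{-1}$ in Lemma~\ref{lem:top} is offset by a gain at the lowest order, which comes from the shock.

\begin{lemma}\label{lem:low}
Under the assumptions of Theorem~\ref{thm:energy}, $A_1^2\lesssim\e^2E_1^2+\|F\|^2$.
\end{lemma}
\begin{proof}
Put $I=\|Dv\|^2+\e^{-1}\|v\|_S^2$. By \eqref{eq:trace}, $\|v\|^2\lesssim\e I$ and $\|v\|_\Sigma^2\lesssim\e^{1/2}I$. Lemma~\ref{lem:green} with $e=|v|$ gives $\B(v)\lesssim I+\|F\|^2$.

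Multiply $Lv=F$ by $w_0v$, where $w_0=w\rho_0/Q$, and integrate by parts. The field $b$ points outward on $\p S$, so the contribution of the shock is
\[
\frac1\e\int_Sw_0v\Dv(bv)\ge\frac1{2\e}\int_S\big(w_0\Dv b-b(w_0)\big)v^2 .
\]
For $b=b_0$ the bracket equals
\[
w_0^2\Dv(X/w)=w_0^2w^{-1}\big(r\dv_gu+\psi_s\big),
\]
which is at least $cw$ by \eqref{eq:convex}. This persists for $b$ when $\e$ is small. With \eqref{eq:coercive} we get
\[
I\lesssim\|Xv\|^2+\big(\|Dv\|+\|F\|\big)\|v\|+\|Dv\|_\Sigma\|v\|_\Sigma\lesssim\|Xv\|^2+\e^{1/4}\big(I+\|F\|^2\big).
\]
Finally, \eqref{eq:trace} gives $\|Xv\|^2\lesssim\e\B(v)+\e^2E_1^2$. Absorbing the terms in $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Choose $\lambda$ so that Lemma~\ref{lem:top} holds at all orders $j\le k$. At order one, Lemmas~\ref{lem:top} and~\ref{lem:low} give $E_1^2\lesssim\e E_1^2+\e^{-1}F_1^2$. Hence $E_1\lesssim\e^{-1/2}F_1$ and $A_1\lesssim F_1$. Since $\theta\ge1/\e$, Lemma~\ref{lem:top} also gives $A_{j+1}\lesssim\theta A_j+F_j$. As $\theta F_{j-1}\le F_j$, the claim follows by induction.
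\end{proof}

\section{Well-posedness of the linearized problem}\label{sec:linear}

We use the following case of \cite[Theorem 1.2]{GM}; see also \cite{R}. Consider a smooth symmetric hyperbolic system on a globally hyperbolic manifold with timelike boundary, whose symbol on the outer conormal has constant rank. Let a smooth subbundle over the boundary be \emph{future admissible}. This means that this symbol is nonnegative on it, and that its rank is the number of nonnegative eigenvalues of the symbol. Then for every smooth, compactly supported source there is a smooth solution with boundary values in the subbundle which vanishes before the source begins.

\begin{lemma}\label{lem:exist}
If $a,b,F$ are smooth and $F=0$ for $t\le t_*$, where $t_*>0$, then there is a smooth $v$ with $Lv=F$, $Bv=0$, $\p_yv|_{y=0}=0$ and $v=0$ for $t\le t_*$.
\end{lemma}
\begin{proof}
Fix $T$. Embed $\Gamma$ in its double, and extend the data in \eqref{eq:a0}, as well as $a_1$, $b_1$ and $F$, to the double. Modify the coefficients outside $[t_*/2,T+1]$ so that they become stationary, and cut off $F$ after time $T$. Extend $b$ independently of $y$. For small $\e$, $a$ is the cometric of a globally hyperbolic manifold with timelike boundary $\{y=0,1\}$, and $b$ is future timelike and tangent to this boundary.

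Let $e_0=b/|b|$, and complete it to a local orthonormal frame $e_0,\dots,e_n$ with $e_n$ the outer normal on the boundary. Use as unknowns $v$, $V_0=\Dv(bv)/|b|$ and $V_i=e_iv$ for $i\ge1$. The $V_i$ are the components of a section of $b^\perp$, so this choice does not depend on the frame. The equation becomes
\[
e_0v=\dots,\qquad e_0V_i-e_iV_0=\dots,\qquad e_0V_0-\textstyle\sum_ie_iV_i=F+\dots,
\]
where the dots are of order zero. This system is symmetric hyperbolic, and its boundary form $-2V_0V_n$ has rank two and one negative eigenvalue. The boundary conditions read $V_n=-\beta V_0$, with $\beta=0$ on the body and $\beta>0$ on the shock. They are future admissible, so a smooth solution exists. The differences $V_i-e_iv$ satisfy a homogeneous linear differential equation along $e_0$, so they vanish. Now restrict $v$ to $\Gamma$ and $t\le T$. By Theorem~\ref{thm:energy}, the solutions for different $T$ agree.
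\end{proof}

\begin{proposition}\label{prop:linear}
There is an integer $\sigma=\sigma(n)\ge2$, and for every $m$ an integer $\beta=\beta(m)\ge1$, such that the following holds for every $R$ and small $\e$. Let $W\in\K_m(R,\theta)$, $i\le m-2\sigma$ and $\delta'\in\{0,\delta\}$.
\begin{itemize}
\item[(a)] If $\dot W\in C^{i+2\sigma}$ vanishes near $t=0$ and $\T(W)\dot W=f$, then on every interval $[0,T]$ with $T\ge1$
\begin{equation}\label{eq:tame}
|e^{\delta't}\dot W|_{i,\theta}\lesssim\theta^\sigma\,|e^{\delta't}r^{-\beta}f|_{i+\sigma,\theta}.
\end{equation}
\item[(b)] If $f\in C^{i+\sigma}$ vanishes for $t\le t_*$, then $\T(W)\dot W=f$ has a solution which vanishes for $t\le t_*$ and satisfies \eqref{eq:tame}.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:lin}, the equation has the form $Lv=F$, $Bv=\tilde F$. Subtracting $\e y^2(y-1)\tilde F/a^{yy}|_{y=1}$ from $v$ reduces it to $\tilde F=0$. This costs a fixed number of derivatives and of powers of $\theta$.

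Apply Theorem~\ref{thm:energy} with $k=i+n+2$ on the strip ending at an arbitrary time $T'\le T$. If $\beta>\lambda$, then
\[
\int_{t\le T'}w\,r^{2\beta}e^{-2\delta't}\,ds\lesssim\big(w\,r^{2\beta}e^{-2\delta't}\big)(T'),
\]
because $w$ grows like $e^{4\delta t}$ at infinity. On the unit $s$-interval ending at $T'$, the unweighted $L^2$ norms of $\theta^{-j}\p^jv$ and $\theta^{-j}D\p^jv$, $j\le k$, are therefore
\[
\lesssim\theta\,\big(r^\beta e^{-\delta't}\big)(T')\,|e^{\delta't}r^{-\beta}F|_{k,\theta}.
\]
Equation \eqref{eq:normal} expresses $\p_y^2v$ through $F$ and derivatives of order at most two which contain at most one $\p_y$. The coefficients are bounded in the norms $|\cdot|_{k-2,\theta}$. By induction on the number of $y$-derivatives, the same bound holds for all derivatives of order at most $k$.

The Sobolev inequality now costs a factor $\theta^{n+2}$. Passing from the fields $\p$ to ordinary derivatives, and from $v$ to $\dot W$, costs a power of $r(T')^{-1}$ depending only on $k$ and $n$. For large $\beta$ this is absorbed by $r^\beta$, which proves (a).

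For smooth $W$ and $f$, statement (b) follows from Lemma~\ref{lem:exist} and (a). In general, approximate $W$ and $f$ by smooth functions and pass to the limit by the Arzel\`a--Ascoli theorem, after increasing $\sigma$ by a fixed amount.
\end{proof}

\section{Global well-posedness}\label{sec:global}

We first correct approximate solutions to exact ones, and then compare nearby solutions.

\begin{proposition}\label{prop:newton}
For all $\ell\ge5$ and $K_0$ there are $m,K,K'$ such that the following holds for every $R$ and small $\e$. If
\[
|W^a-\h|_m\le R\e\qquad\text{and}\qquad|\N(W^a)|\le\e^K\min(1,t)^{K'},
\]
then there is a solution of $\N(W)=0$ for all $t\ge0$ with $|W-W^a|_\ell\le\e^{K_0}$. All derivatives of $W-W^a$ of order at most $\ell$ vanish at $t=0$.
\end{proposition}
\begin{proof}
Put $\tau=\ell+\sigma+4$ and choose $K>4\tau+K_0$. Then choose $m$ with $m-2\ge K(\ell+\sigma)$ and $m':=m-2\sigma>3K+2\sigma+11$. Let $\beta=\beta(m)$ and $K'=2K\beta$.

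We need smoothing operators $S_\theta$ on functions which vanish near $t=0$. Extend such a function across the boundary, and convolve in charts, at scale $1/\theta$, with a kernel whose moments of orders $1,\dots,m$ vanish. Take the kernel one-sided in $t$, so that vanishing for $t\le t_*$ is preserved. Finally subtract $y$ times the $y$-derivative at $y=0$ to restore the slip condition. For functions satisfying that condition,
\[
|S_\theta f|_i\lesssim\theta^{(i-\ell+1)_+}|f|_\ell\quad(i\le m),\qquad |f-S_\theta f|_2\lesssim\theta^{3-m'}|f|_{m'}.
\]

Set $\theta_0=1/\e$, $\theta_{j+1}=\theta_j^{3/2}$ and $t_j=\theta_j^{-1/\beta}$. Starting from $W_0=W^a$, define by Proposition~\ref{prop:linear}(b)
\[
f_j=\N(W_j),\qquad \T(W_j)\dot W_j=-\chi(t/t_j)f_j,\qquad W_{j+1}=W_j+S_{\theta_{j+1}}\dot W_j .
\]
We prove by induction that
\[
W_j\in\K_m(R+1,\theta_j),\qquad |f_j|_0\le\theta_j^{-K},\qquad W_j=W^a\ \text{ for }t\le2t_j .
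\]
This holds for $j=0$. Assume it up to $j$. The first property gives $|f_j|_{m-2,\theta_j}\lesssim1$. Interpolating with the second, we get $|f_j|_{\ell+\sigma,\theta_j}\lesssim\theta_j^{1-K}$. The factor $r^{-\beta}\chi(t/t_j)$ costs at most $t_j^{-\beta}=\theta_j$ in these norms. So \eqref{eq:tame} yields
\begin{equation}\label{eq:step}
|\dot W_j|_\ell+|S_{\theta_{j+1}}\dot W_j|_\ell\lesssim\theta_j^{\tau-K},\qquad |\dot W_j|_{m'}\lesssim\theta_j^{m'+\sigma+1}.
\end{equation}
Summing over the steps gives $|W_{j+1}-W^a|_i\lesssim\e^{K-\tau}\theta_{j+1}^{(i-4)_+}$ for $i\le m$, which proves the first property for $j+1$. The third follows from $2t_{j+1}\le t_j$. For the second, write
\[
f_{j+1}=\big(1-\chi(t/t_j)\big)f_j+\mathcal R+\N'(W_j)(S_{\theta_{j+1}}-1)\dot W_j+O\big(|S_{\theta_{j+1}}\dot W_j|_2^2\big).
\]
The first term is supported in $t\le2t_j$, where $f_j=\N(W^a)$, so it is $O(\theta_j^{-2K})$. The second and fourth terms are $O(\theta_j^{2\tau-2K})$. The third is $O(\theta_j^{\sigma+(11-m')/2})$. All these exponents are smaller than $-3K/2$, so $|f_{j+1}|_0\le\theta_{j+1}^{-K}$ for small $\e$.

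By \eqref{eq:step}, the sequence $W_j$ converges in $C^\ell$, and its limit has the stated properties.
\end{proof}

\begin{lemma}\label{lem:compare}
For every $\ell\ge0$ there are $M$ and $K$ such that the following holds for every $R$ and small $\e$. Let $\N(W)=0$ and $|W-\h|_{2M}\le R\e$. If $|W'-W|_{2M}\le\e^K$ and $W'-W=O(t^M)$, then
\[
|e^{\delta t}(W'-W)|_\ell\le\e^{-K}\,|e^{\delta t}\N(W')|_{M-2}.
\]
\end{lemma}
\begin{proof}
Take $\theta=1/\e$, $\beta=\beta(\ell+2\sigma+4)$, $M=\ell+2\sigma+\beta+4$ and $K=\ell+\sigma+1$. The difference $\Delta=W'-W$ satisfies $\T(W)\Delta=\N(W')-\mathcal Q$, where $\mathcal Q$ is quadratic in the $2$-jet of $\Delta$. Applying \eqref{eq:tame} to $\chi(t/t_*)\Delta$ and letting $t_*\to0$ shows that it holds for $\Delta$. Both $\N(W')$ and $\mathcal Q$ are $O(t^{M-2})$, so by Taylor's formula the factor $r^{-\beta}$ costs $\beta$ derivatives. On $[0,T]$ we obtain
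\[
|e^{\delta t}\Delta|_\ell\lesssim\e^{1-K}\big(|e^{\delta t}\N(W')|_{M-2}+|e^{\delta t/2}\Delta|_M^2\big).
\]
Interpolation on unit time intervals gives $|e^{\delta t/2}\Delta|_M^2\lesssim|e^{\delta t}\Delta|_0|\Delta|_{2M}\le\e^K|e^{\delta t}\Delta|_0$. Absorb this term and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $M,K$ be given by Lemma~\ref{lem:compare} at order $0$, and assume $\ell\ge2M+2K+3$.

\emph{Existence.} Lemma~\ref{lem:approx} and Proposition~\ref{prop:newton} give a global solution with $|W-\h|_{\ell+1}\lesssim\e$. In particular \eqref{eq:bound} holds and $\p_y(yW)>0$, so \eqref{eq:layer} defines a flow. By \eqref{eq:grad}, the velocity in the layer is $u+O(\e)$ and the density is $\rho_0+O(\e)>\e$. The layer has thickness $O(\e t)$ as $t\to0$, so the initial values are attained in $L^1_{\rm loc}$.

\emph{Uniqueness.} Let $W'$ be another solution satisfying \eqref{eq:bound}. The corresponding pairs $\Xi,\Xi'$ are bounded in $C^{\ell-1}$ and solve $\G^0=\G^0-\G$. The right-hand side is Lipschitz from $C^{i+2}$ to $C^i$ with constant $O(\e)$. By \eqref{eq:G0} and Lemma~\ref{lem:transport},
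\[
|\Xi'-\Xi|_i\lesss\e|\Xi'-\Xi|_{i+2}.
\]
Applying this $K+1$ times gives $|W'-W|_{2M}\le\e^K$. By \eqref{eq:indicial}, the Taylor coefficients of $\Xi$ and $\Xi'$ at $t=0$ agree up to order $M$. Lemma~\ref{lem:compare} now gives $W'=W$.

\emph{Convergence.} For small $\tau>0$ put
\[
W'(t)=W(t)+\chi(t-1)\big(W(t+\tau)-W(t)\big).
\]
Since $\N$ is autonomous for $t\ge2$, $\N(W')$ is supported in $2\le t\le3$, and it is $O(\tau)$ in $C^{M-2}$. Apply Lemma~\ref{lem:compare}, divide by $\tau$ and let $\tau\to0$. This gives $|\p_tW|\lesssim\e^{-K}e^{-\delta t}$ for $t\ge3$. So $W$ has a limit $\W_*$, and $|\W_*-h_*|_\ell\lesssim\e$. Combining this with \eqref{eq:bound} and Lemma~\ref{lem:transport},
\[
|\W(t)-\W_*|\lesssim e^{-\kappa t}+\min\big(\e,\e^{-K}e^{-\delta t}\big)\lesssim e^{-\delta t/(K+1)} .
\]
Interpolation with the bound in $C^{\ell+1}$, on unit time intervals, gives the stated convergence and shows that $\W_*$ is a steady solution.

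Its shock lies at the distance $\e h_*+O(\e^2)>0$ from the body. The field $u$ vanishes at the minimum of $x_1$ on $\Gamma$, and $|u|>c_0$ on $\p\Gamma$. Hence the flow is subsonic over the first point and supersonic over $\p\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
We now use the setting $r=1$, $\h=h_*$. Let $M,K_1$ be given by Lemma~\ref{lem:compare} at order $\ell$. Let $m,K_2,K'$ be given by Proposition~\ref{prop:newton} with $2M$ and $K_1+1$ in place of $\ell$ and $K_0$. Choose $N$ larger than $m$, $K_1+1$, $K_2$ and $K'+2$. By Theorem~\ref{thm:1} at a sufficiently high order, $|\W_*-h_*|_N\lesssim\e$. Put
\[
W^a=\W_*+\big(1-\chi(2t)\big)(\W^\flat-\W_*).
\]
Then $\N(W^a)$ is supported in $t\le1$, satisfies $|\N(W^a)|_{N-2}\lesssim d\le\e^N$, and is $O(t^{N-2})$. Proposition~\ref{prop:newton} gives a global solution $\W$ with the Cauchy data of $\W^\flat$. Lemma~\ref{lem:compare} with $W'=W^a$ gives $|e^{\delta t}(\W-W^a)|_\ell\lesssim\e^{-K_1}d$. The theorem follows with $K=K_1+1$.
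\end{proof}

\section{Examples of blunt noses}\label{sec:ex}

\subsection{Bodies of positive curvature}

Suppose that the principal curvatures of a compact convex body lie in $[k_-,k_+]$, with $k_->0$. Let $\Gamma_\eta=\{-e_1\cdot\nu\ge\eta\}$, which is a disc by the Gauss map. Its outer conormal has the direction of $\mathrm{II}(\nabla^gx_1)$. Hence $e_1\cdot\n\ge(k_-/k_+)\sqrt{1-\eta^2}$ on $\p\Gamma_\eta$, and $\Gamma_\eta$ is a blunt nose for all small $\eta$. These sets exhaust the windward side.

At the tip $u=0$, $\rho_0=1$ and $Q=q$, so \eqref{eq:h} becomes an ordinary differential equation. Let $k_0$ be the sum of the principal curvatures there. By Theorem~\ref{thm:1}, the stand-off distance of the shock is
\[
\frac\e{k_0}\big(1-e^{-qk_0t}\big)+O(\e^2),
\]
uniformly for $t\ge0$.

\subsection{The circular cylinder and the sphere}

For the unit ball in $\RR^n$, let $\vartheta$ be the angle from the tip. The cap $\{\vartheta\le\vartheta_1\}$ with $\vartheta_1<\pi/2$ is a blunt nose exactly when $\tan^2\vartheta_1>(\gamma-1)/2$. Here $|u|=q\sin\vartheta$ and $Q=q\cos\vartheta$, and \eqref{eq:h} has the solution
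\[
h(t,\vartheta)=\frac{1-(\cosh qt+\cos\vartheta\,\sinh qt)^{1-n}}{(n-1)\,(1-q^2\sin^2\vartheta)^{1/(\gamma-1)}} .
\]
The shock is at the distance $\e h+O(\e^2)$ from the body for all times. By Theorem~\ref{thm:2}, its limit also attracts small perturbations which break the rotational symmetry.

\end{document}
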